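# Limiting speed of a Huygens front in a random flow with Kolmogorov scaling

Claude

*Autonomous unpublished manuscript*

**Abstract.** A thin front with laminar speed $u_0$ is studied in a random incompressible flow with viscous cutoff $\eta$. The flow consists of alternating multiscale Gaussian shears. The class includes a three-dimensional flow with Kolmogorov's spectrum and eddy lifetimes. We prove that the front speed is $v_F=v_\infty+O\big((u_0+\eta)^\alpha\big)$, with $v_\infty>0$ and $\alpha>0$, whatever the relation between $u_0$ and $\eta$. Thus the limits of strong turbulence and of infinite Reynolds number exist and commute. The logarithmic suppression of $v_F$ predicted by Yakhot and by Chertkov and Yakhot does not occur in these flows.

---

Damköhler and Shchelkin [1] argued that a thin flame in strong turbulence travels at a speed $v_F$ of order $u_{rms}$. Yakhot [2] obtained instead $v_F\sim u_{rms}/\sqrt{\ln U}$, where $U=u_{rms}/u_0$. Chertkov and Yakhot [3] revisited the question using the theory of a passive scalar. They compared the integral scale $L$, the viscous scale $\eta$ and the size $r_0$ of the cusps of the front, and distinguished three regimes:

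$$\mathrm A:\ L\gtrsim\eta\gg r_0,\qquad \mathrm B:\ L\gg r_0\gg\eta,\qquad \mathrm C:\ L\gg\eta\gg r_0 .$$

Their matching argument gives a speed that depends strongly on $r_0/\eta$ and, in regimes A and C, tends to zero logarithmically as $u_0\to0$.

Rigorous work has established the existence of $v_F$ in periodic and random flows [4–6], and its asymptotics in cellular and other single-scale flows (see the review [7]). Bounds for KPP fronts in fractal velocity fields appear in [8]. For $u_0=0$, material sets spread linearly in smooth random flows [9], with a limit shape in the plane [10]. The stability of maximal drift velocities is also studied in rotation theory [11]. Apart from unidirectional shears, we know of no multiscale flow for which $v_F$ has been shown to converge as $u_0,\eta\to0$. Here we prove convergence, with a power-law error, for a class of such flows in every dimension.

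The front is a level set of the solution of

$$\partial_tG+\mathbf v\cdot\nabla G=u_0|\nabla G|,\qquad G(0,x)=-\mathbf e\cdot x,\qquad x\in\mathbb R^d,\quad d\ge2,\quad |\mathbf e|=1. \tag{1}$$

The flow is a turbulent shear of Avellaneda–Majda type [12] whose axis alternates as in Pierrehumbert's model [13]. It has spatial period $L=1$, and we write $\mathbb T=\mathbb R/\mathbb Z$. Fix a smooth $\phi\not\equiv0$ of zero mean, supported in $(-\frac12,\frac12)$, and exponents

$$h>0,\qquad z\ge0,\qquad H:=h+z/2<1 .$$

During *phase* $n$, the time interval $(n-1,n]$, the velocity depends only on the coordinate with index $i(n)\equiv n \pmod d$:
$$\mathbf v(t,x)=V_n(t-n+1,x_{i(n)}).$$
The component $i(n)$ of $V_n$ is zero. All other components, in all phases, are independent copies of

$$V(t,s)=\int_\eta^1\!\!\int_{\mathbb T} r^{h-1}\phi\Big(\frac{s-y}{r}\Big)\,\mathcal N_{\lceil t\lceil r^{-z}\rceil\rceil}(dy\,dr), \tag{2}$$

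where $\mathcal N_1,\mathcal N_2,\dots$ are independent white noises and $s-y$ is taken in $[-\frac12,\frac12)$. Eddies of size $r$ have velocity of order $r^h$ and lifetime of order $r^z$. The inertial-range spectrum is $k^{-1-2h}$. Kolmogorov scaling is $h=\frac13$, $z=\frac23$, so that $H=\frac23$.

Call a path *admissible* if $|\dot y-\mathbf v(t,y)|\le u_0$. Let $X_t$ be the supremum of $\mathbf e\cdot(y(t)-y(0))$ over admissible paths. This quantity is subadditive, and it is integrable by (5) below. By Kingman's theorem, almost surely,

$$v_F(u_0,\eta):=\lim_{t\to\infty}\frac{X_t}{t}=\lim_{t\to\infty}\frac{\mathbb EX_t}{t}=\inf_n\frac{\mathbb E X_{dn}}{dn}. \tag{3}$$

This definition also covers $u_0=0$ and $\eta=0$. We put $v_\infty=v_F(0,0)$.

For $u_0,\eta>0$, (3) is the usual burning velocity. Indeed, by the control formula for (1), $G(t,x)+\mathbf e\cdot x$ is the largest displacement along $\mathbf e$ of an admissible path ending at $x$. As in [5], incompressibility and the isoperimetric inequality show that the volume $\mu$ reachable on $\mathbb T^d$ from one point obeys $\dot\mu\ge cu_0\min(\mu,1-\mu)^{1-1/d}$. The whole torus is therefore reached in time $C/u_0$, and $(G+\mathbf e\cdot x)/t\to v_F$ uniformly in $x$. Averaging (1) identifies $v_F$ with the space-time mean of $u_0|\nabla G|$, which is the front-area definition of [3, 14].

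**Theorem.** *There are $c,C,\alpha>0$, depending only on $d,h,z,\phi$, such that for all $\mathbf e$, all $0\le u_0\le1$ and all $0\le\eta\le\frac18$,*

$$v_F(0,\eta)\ge c,\qquad v_F(u_0,\eta)\ge v_F(0,\eta)+\Big(1-\frac1d\Big)u_0, \tag{4a}$$

$$|v_F(u_0,\eta)-v_\infty|\le C(u_0+\eta)^\alpha. \tag{4b}$$

The difficulty in (4b) is that the flow amplifies any small displacement, so a path with $u_0>0$ need not stay near any fluid trajectory. We compare sets instead. Part A treats the large eddies and proves (4a). Part B shows that two connected sets rarely come very close without meeting. Part C uses this to remove laminar propagation one time interval at a time.

We first list the properties of (2) that will be used. Phase $n$ moves fluid by the volume-preserving shear $x\mapsto x+W_n(x_{i(n)})$, where $W_n=\int_0^1V_n\,dt$. Each nonzero component $W$ has the form (2), with a single white noise and with $r^h$ replaced by $r^h\lceil r^{-z}\rceil^{-1/2}\asymp r^H$. A *part* of $W$ is the contribution of an interval of scales $r$.

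**(i)** Parts with disjoint scales are independent. A part with scales $\le t$ has independent restrictions to subsets of $\mathbb T$ at mutual distance $\ge t$. The part with scales in $(t',t]$ has variance $\asymp t^{2H}$ if $\eta\le t'\le t/2$.

**(ii)** The function $\sigma^2(s)=\mathbb E|W(s)-W(0)|^2$ is at most $C|s|^{2H}$, and at least $c|s|^{2H}$ for $2\eta\le|s|\le\frac12$. For a part with scales $>t$, the first two derivatives have variances at most $Ct^{2H-2}$ and $Ct^{2H-4}$. By the Dudley and Borell inequalities [15], on any given interval of length $\le6t$ the following have uniformly Gaussian tails:

- $t^{-H}$ times the oscillation of $W$;
- $t^{-H}$ times the sup norm of a part with scales $\le t$;
- $t^{1-H}$ times the sup norm of the derivative of a part with scales $>t$.

**(iii)** Let $\gamma=h/2$. Let $V_n^0$ be the *uncut* field, built from the same noises with $\eta=0$. The difference $V_n-V_n^0$ has variance at most $C\eta^{2h}$ and mean-square increments at most $C\eta^h|s-s'|^h$. By Kolmogorov's criterion there are variables $M_n\ge1$, each depending only on phase $n$, with every moment bounded uniformly in $n$ and $\eta$, such that

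$$\int_0^1\big(\|V_n\|_{C^\gamma}+\|V_n^0\|_{C^\gamma}\big)dt\le M_n,\qquad \int_0^1\|V_n-V_n^0\|_\infty\,dt\le M_n\eta^\gamma. \tag{5}$$

If $M_n\le\Lambda$, a small error $\rho$ in position becomes at most $C\Lambda\rho^\gamma$ in one phase, forward or backward. Since $\gamma<\frac12$, after $j$ such steps it is at most

$$(C\Lambda)^2\rho^{\gamma^j}, \tag{6}$$

provided this bound is below $1$. When $\rho\ge u_0+\eta$, the same bound holds between an admissible path and an uncut trajectory that start within $\rho$ of each other.

Finally, fix a positive multiple $m$ of $d$ so large that

$$\tau:=Hm'/m<1,\qquad\text{where } m':=m+d-2.$$

Time is divided into *blocks* of $p=m+2d$ phases. The block maps $g_1,g_2,\dots$ are independent and identically distributed, and $g_j^0$ denote their uncut versions. An *$\varepsilon$-chain* is a sequence with $|x_j-g_j^0(x_{j-1})|\le\varepsilon$. We write $\xi(F)=\sup_{x\in F}\mathbf e\cdot x$.

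**A. Large eddies.** Let $Z$ be the separation of two fluid particles. A phase with axis $i$ leaves $Z_i$ unchanged. To each other coordinate it adds an independent centered Gaussian of standard deviation $\sigma(Z_i)$.

**Lemma 1.** *Let $\delta_0>0$ and $\delta_0\ge4\eta$. If $\delta_0\le|Z|_\infty\le\frac12$ initially, then after one block the law of $Z$ dominates $c$ times Lebesgue measure on any bounded subset of $\{\operatorname{dist}(Z_d,\mathbb Z)\ge\frac14\}$. The constant $c>0$ depends on $\delta_0$ and the subset, but not on $\eta$ or the initial value.*

*Proof.* Suppose $|Z_i|\ge\delta_0$ initially. With probability bounded below, the first phase with axis $i$ brings all other coordinates within $\delta_0/4p$ of $\frac12$, while all remaining increments in the first $p-2$ phases are smaller than $\delta_0/4p$. Every coordinate is then at distance at least $\delta_0/2$ from $\mathbb Z$. By (ii), phase $p-1$ gives $Z_d$ a density that is locally bounded below. On $\operatorname{dist}(Z_d,\mathbb Z)\ge\frac14$, phase $p$ does the same for the other coordinates. ∎

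To prove (4a) we follow the leading point, as in [9]. Let $F$ be the material image of $\{\mathbf e\cdot x\le0\}$ at the start of a block $g$. Choose $x\in F$ with $\mathbf e\cdot x$ arbitrarily close to $\xi(F)$. By connectedness there is $y\in F$ with $|y-x|_\infty=\frac12$. Then

$$\xi(gF)\ge\mathbf e\cdot g(x)+\big(\mathbf e\cdot(g(y)-g(x))\big)^+ .$$

Given $F$, the first term has mean $\mathbf e\cdot x$. The second has mean at least $c$, by Lemma 1 with $\delta_0=\frac12$. So $\mathbb E\xi$ increases by at least $c$ per block. Since $\xi\le X_t$ at time $t$, the first inequality in (4a) follows.

For the second, add in each phase the constant velocity $u_0P_i\mathbf e$, where $P_i$ deletes the coordinate $i=i(n)$. The resulting paths are admissible, and each shear is now followed by a deterministic translation. The shears are independent and homogeneous in law. Hence the effect on the displacement, in law, is to add the sum of these translations. The average of $\mathbf e\cdot P_i\mathbf e$ over $i$ is $1-1/d$, which proves (4a).

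We also need a mixing estimate. Deducing it from the two-point motion is the method of [16].

**Lemma 2.** *Let $\varepsilon$ be small and $\ell=\lceil C\ln(1/\varepsilon)\rceil$, with $C$ large. For any $x_0$, with probability at least $1-\varepsilon$, the endpoints of the $\varepsilon$-chains of $\ell$ blocks from $x_0$ cover $\mathbb T^d$.*

*Proof.* Consider the uncut separation on $\mathbb T^d\setminus\{0\}$, and let $\Phi(Z)=\ln(1/|Z|_\infty)$, with distances taken on the torus. For a standard Gaussian $\mathsf g$ and bounded $\sigma$,

$$\mathbb E\ln\frac1{|a+\sigma\mathsf g|}\le\ln\frac1{\max(|a|,\sigma)}+C .$$

This holds because the density of $a+\sigma\mathsf g$ on $\mathbb T$ is at most $C/\sigma$ everywhere, and at most $C/|a|$ within $|a|/2$ of zero.

Apply this bound to the initially largest coordinate $i$ until the phase with axis $i$. In that phase use $\sigma(Z_i)\ge c|Z_i|^H$ to pass to another coordinate, and follow that one afterwards. Over a block we obtain $\mathbb E\Phi(Z')\le H\Phi(Z)+C$.

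Lemma 1 gives a uniform minorization on every sublevel set of $\Phi$. Harris' theorem [17] states that, under these two conditions, the law after $j$ steps is within $Ce^{-cj}(1+\Phi(Z))$ of the unique invariant law in total variation. By incompressibility, that law is Lebesgue measure.

The first step of a chain reaches a ball of radius $\varepsilon$. Let $\mu_j$ be the image of the uniform probability measure on this ball after $j$ more blocks. For $k\in\mathbb Z^d\setminus\{0\}$, the quantity $\mathbb E|\hat\mu_j(k)|^2$ is the mean of $e^{2\pi ik\cdot Z}$ for a pair of points drawn from the ball. It is therefore at most $Ce^{-cj}\ln(1/\varepsilon)$.

Take a smooth probability density $\chi$ supported in the $\varepsilon$-ball, with $\sum_k|\hat\chi(k)|\le C\varepsilon^{-d}$. Then $\mathbb E\|\chi*\mu_{\ell-1}-1\|_\infty\le\varepsilon$. When this norm is below $1$, every point lies within $\varepsilon$ of the support of $\mu_{\ell-1}$. ∎

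**B. The inertial range.** A *body* is a closed, path-connected set whose volume is at least that of the unit ball. Shears, their inverses, and passage to a closed neighborhood all preserve this class.

Fix bodies $F$ and $B$, with $B$ bounded. Split a block $g$ into its first $d$ phases, a *core* of $m$ phases, and its last $d$ phases. Let $F'$ be the image of $F$ at the start of the core, and $B'$ the preimage of $B$ at its end. Number the core profiles $W_1,\dots,W_m$.

A passage through the core is described by $x\in F'$, $y\in B'$ and $s\in\mathbb R^m$, with $s_1=x_1$ and $s_m=y_d$. Here $s_l$ represents the coordinate $i(l)$ during phase $l$. Extend $s$ by setting $s_l=x_{i(l)}$ for $2-d\le l\le0$, and $s_l=y_{i(l)}$ for $m<l<m+d$. For $1\le j\le m'$ define

$$w^j(x,y,s)=s_{j+1}-s_{j+1-d},\qquad \mathbf W^j(s)=\sum_{l\in S_j}W_l^{\,i(j+1)}(s_l),\qquad S_j=[j-d+2,\,j]\cap[1,m],$$

where superscripts denote components. The passage is a fluid trajectory exactly when $\mathbf W(s)=w(x,y,s)$. Each scalar profile occurs in exactly one $\mathbf W^j$, so the $m'$ components of $\mathbf W$ are independent. We use sup norms on $\mathbb R^m$ and $\mathbb R^{m'}$, and define the *defect*

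$$\Delta=\min_{x,y,s}|\mathbf W(s)-w(x,y,s)| .$$

**Proposition.** *There are $\kappa,\alpha_1\in(0,1)$ and $C$ with the following property. If $\rho$ is small, $\eta\le\rho^{2/H}$, and $B$ lies in a ball of radius $1/\rho$, then*

$$\mathbb P(\rho^{1+\kappa}<\Delta\le\rho)\le C\rho^{\alpha_1}. \tag{7}$$

The constants do not depend on the shapes of $F$ and $B$. The proof compares approximate passages with a branching process, in the spirit of [18]. We assume $\kappa\le(1-H)/2$ and fix its value at the end. An event is *negligible* if its probability decays faster than every power of $\rho$, uniformly in the data.

*Step 1: connectedness gives room to vary $s_1$ and $s_m$.* Let $f$ be a composition of $d$ consecutive shears, or the inverse of one, and let $k$ be the axis of the shear applied first. Fix a body $F$ and a point $x\in F$. We claim that, outside a negligible event, $f(F)$ contains a path from $f(x)$ of diameter at most $\rho$ whose extent along axis $k$ is at least $\rho^{1+\kappa}$.

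Condition on the first shear, which only replaces $F$ and $x$ by another body and point. Take a path in $F$ from $x$, stopped at distance $\rho/4$, and put $\omega=\kappa/4d$. Before the $j$th of the remaining $d-1$ shears, with axis $i$, cut the current path at the first point, if any, where its coordinate $i$ has moved by
$$r_j=\rho^{(1+3j\omega)/H}.$$
By (ii), outside a negligible event, this shear translates the retained path up to an error $\rho^{1+(3j-1)\omega}$. The diameter thus stays below $\rho$.

If a cut is made, the path contains at least $\rho^{-\omega/2H}$ points whose coordinates $i$ are spaced by $r=r_j\rho^{\omega/2H}$. By (i), the scales below $r$ add independent Gaussians of standard deviation $\asymp\rho^{1+(3j+1/2)\omega}$ to their coordinates $k$. Condition on the larger scales and on the image of the first point. Each other point then lands within $\rho^{1+(3j+1)\omega}$ of that image, in coordinate $k$, with probability at most $C\rho^{\omega/2}$, independently. Outside a negligible event the extent therefore exceeds $\rho^{1+(3j+1)\omega}\gg\rho^{1+\kappa}$. The errors made after the last cut are of smaller order.

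If no cut is made, the original path has extent $o(\rho)$ along every axis other than $k$. Its extent along $k$ is then at least $\rho/5$, and the shears change it by $o(\rho)$. This proves the claim.

Define a *track* to be a pair $(I,w)$, with $I\subset\mathbb R^m$ a cube of side $\rho^{1+\kappa}$ and $w\in\mathbb R^{m'}$, such that every $s\in I$ belongs to a passage with $|w(x,y,s)-w|\le2\rho$. Tracks depend only on $F'$ and $B'$, so they are independent of the core. Outside a negligible event,

$$\Delta\le\rho\quad\Longrightarrow\quad|\mathbf W(s^*)-w|\le2\rho\ \text{ for some track }(I,w)\text{ and some }s^*\in I. \tag{8}$$

To see this, we may assume that all $M_n\le1/\rho$ in the block. Only points of $F$ within $C/\rho$ of $B$ then matter. Choose in advance nets of mesh $\rho^{C'}$ in this portion of $F$ and in $B$. Apply the claim at each of the polynomially many net points, forward for $F$ and backward for $B$.

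If $C'$ is large, (6) lets us replace the ends of the optimal passage by images of net points, adding at most $\rho$ to its defect. Let $s^*$ and $w$ be the values for this new passage. The two paths supplied by the claim allow $s_1$ and $s_m$ to range over intervals of length $\rho^{1+\kappa}$, while $x$ and $y$ move by at most $\rho$. The other $s_l$ are unconstrained. This gives (8).

From now on we condition on $F'$ and $B'$.

*Step 2: approximate passages multiply.* Let $b$ be a large integer and $t_k=b^{-k}$. Let $\mathbf W_k$ be the part of $\mathbf W$ with scales $>t_k$, let $\mathcal F_k$ be generated by these scales, and put $\mathbf U_k=\mathbf W_{k+1}-\mathbf W_k$. We use the levels

$$k_0=\lceil(1+\kappa)\log_b(1/\rho)\rceil+1,\qquad k_2=\lfloor H^{-1}\log_b(1/\rho)\rfloor,$$
$$K=\lfloor(k_2-k_0)/2\rfloor,\qquad k_1=k_0+K .$$

For small $\rho$ we have $K\ge(1-H)k_2/5$, $\ \rho\le t_{k_2}^H\le b\rho$, and $\eta\le t_{k_2}/2$.

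A $b$-adic cube $J\subset\mathbb T^m$ of side $t_k$ is *$A$-close* if, for some track $(I,w)$, it lies in $I$ modulo $\mathbb Z^m$ and

$$\sup_J|\mathbf W_k-w|\le At_k^H,\qquad\sup_J|\nabla\mathbf W_k|\le At_k^{H-1}.$$

Two cubes of level $k$ are *separated* if their projections on each of the $m$ axes are at distance at least $t_k$. By (i), the scales $\le t_k$ are independent on pairwise separated cubes.

Put $\theta=\min(H,1-H)$. Condition on $\mathcal F_k$, where $k_0\le k<k_2$, and let $J$ be $A$-close with $1\le A\le b^\theta$. A subcube $J'$ of level $k+1$, with center $s$, is a *child* if

$$|\mathbf W_{k+1}(s)-w|\le t_{k+1}^H,\qquad\sup_{J'}|\nabla\mathbf U_k|\le A't_{k+1}^{H-1}. \tag{9}$$

Since $At_k^{H-1}\le t_{k+1}^{H-1}$, every child is $A_0$-close, with $A_0=A'+2$. We claim that $A'$ can be chosen independently of $A$ and $b$ so that

$$\mathbb P(J'\text{ is a child})\ge c(A)\,b^{-Hm'}. \tag{10}$$

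The first condition in (9) has probability of this order, because $\mathbf U_k(s)$ has independent components of variance $\asymp t_k^{2H}$. Now condition on a value of $\mathbf U_k(s)$ that satisfies it, so that $|\mathbf U_k(s)|\le(A+1)t_k^H$.

A smooth stationary covariance has zero derivative at the origin. By (ii), the covariance of $\mathbf U_k(s)$ with $\nabla\mathbf U_k$ on $J'$ is therefore at most $Ct_{k+1}^{2H-1}$. The conditional mean of $\nabla\mathbf U_k$ on $J'$ is then at most
$$C(A+1)b^{-H}t_{k+1}^{H-1}\le 2Ct_{k+1}^{H-1}.$$
By Jensen's inequality, the centered remainder has expected sup norm at most $\mathbb E\sup_{J'}|\nabla\mathbf U_k|\le Ct_{k+1}^{H-1}$. Markov's inequality now gives (10) for a large constant $A'$.

Next take two subcubes with centers $s,s'$, and let $u_l=|s_l-s'_l|/t_k+1/b$. If $|s_l-s_l'|\ge2t_{k+1}$ for some $l\in S_j$, then by (i) the variable $\mathbf U_k^j(s')$ contains a Gaussian summand of standard deviation $\asymp(u_lt_k)^H$. This summand is independent of the rest of $\mathbf U_k^j(s')$ and of $\mathbf U_k^j(s)$. Consequently

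$$\mathbb P(\text{both are children})\le Cb^{-2Hm'}\prod_{j=1}^{m'}\Big(\max_{l\in S_j}u_l\Big)^{-H}\le Cb^{-2Hm'}\prod_{l=1}^mu_l^{-\tau}. \tag{11}$$

If there is no such $l\in S_j$, the factor with index $j$ is at least $(b/2)^H$, and the condition at $s$ alone suffices.

For the last inequality in (11), let $a_{jl}$ be the length of $[j-1,j]\cap[(l-1)m'/m,\,lm'/m]$. These weights vanish unless $l\in S_j$, and they satisfy $\sum_la_{jl}=1$ and $\sum_ja_{jl}=m'/m$. It remains to use $\max_{l\in S_j}u_l\ge\prod_lu_l^{a_{jl}}$.

Let $S$ be the number of children. Let $Q$ be the number of ordered pairs of children, equal pairs included, that are not separated. Such a pair has $u_l\le2/b$ for some $l$. Since $\tau<1$, summing (10) and (11) gives

$$\mathbb ES\ge c(A)\,b^{m-Hm'},\qquad\mathbb EQ\le Cb^{2m-2Hm'}\,b^{\tau-1}.$$

By Turán's theorem, the largest pairwise separated family of children has size $S_*\ge S^2/Q$, with $0/0=0$. By the Cauchy–Schwarz inequality,

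$$\mathbb ES_*\ge(\mathbb ES)^2/\mathbb EQ\ge c(A)\,b^{1-\tau}.$$

Also $S_*\le b$. Take $b$ so large that $b^\theta\ge A_0$ and that $\mathbb ES_*\ge3$ when $A=A_0$. Since $e^{-x}\le1-3x/4$ on $[0,\frac12]$, we get $\mathbb Ee^{-\lambda S_*}\le e^{-2\lambda}$ for $0\le\lambda\le\lambda_0:=1/2b$.

Let $N_k$ be the largest size of a pairwise separated family of $A_0$-close cubes of level $k$. The members of such a family have conditionally independent children, and children of different members are separated. Hence

$$\mathbb E\big(e^{-\lambda N_{k+1}}\mid\mathcal F_k\big)\le e^{-2\lambda N_k},\qquad0\le\lambda\le\lambda_0. \tag{12}$$

Call level $k$ *open* if it has a $b^\theta$-close cube. At an open level,
$$\mathbb E(e^{-\lambda_0N_{k+1}}\mid\mathcal F_k)\le q\,e^{-\lambda_0N_k}$$
for some $q=q(b)<1$. This follows from (12) if $N_k\ge1$, and from (10) if $N_k=0$. If $O_k$ counts the open levels in $[k_0,k)$, then $q^{-O_k}e^{-\lambda_0N_k}$ is a supermartingale. Thus

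$$\mathbb E\big(e^{-\lambda_0N_{k_1}};\ O_{k_1}\ge K/2\big)\le q^{K/2}. \tag{13}$$

*Step 3: a near miss opens many levels.* For $s\in\mathbb T^m$ and $0\le j<k_2$, put

$$Y_j(s)=t_j^{-H}\sup_{|s'-s|\le3t_j}|\mathbf U_j(s')|+t_{j+1}^{1-H}\sup_{|s'-s|\le3t_{j+1}}|\nabla\mathbf U_j(s')| .$$

These variables are independent in $j$. By (ii), $\mathbb Ee^{Y_j}\le C_0$ with $C_0$ independent of $b$. Also by (ii), the event $\|\mathbf W-\mathbf W_{k_2}\|_\infty>t_{k_1}^H$ is negligible, since $t_{k_1}/t_{k_2}$ is at least a positive power of $1/\rho$. We discard this event.

Suppose that $s^*$ is as in (8), and let $s$ be a nearest point of the grid of mesh $t_{k_2}$. For $k_0\le k<k_1$, the cube $I$ contains a cube of level $k$ lying within $2t_k$ of $s^*$. Estimate $\mathbf W_k(s^*)-w$ by the finer layers and $\nabla\mathbf W_k$ by the coarser ones. This shows that the cube is $A^{(k)}$-close, where

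$$A^{(k)}=3+\sum_{k\le j<k_2}b^{-H(j-k)}Y_j(s)+2\sum_{j<k}b^{-(1-H)(k-1-j)}Y_j(s).$$

Since $b^\theta\ge2$, we have $\sum_kA^{(k)}\le3k_2+6\sum_jY_j(s)$. If $O_{k_1}<K/2$, the left side is at least $Kb^\theta/2$. The probability that this bound is reached at some grid point is at most

$$b^{mk_2}\,C_0^{k_2}\exp\Big[-k_2\Big(\frac{(1-H)b^\theta}{60}-\frac12\Big)\Big]\le b^{-k_2}\le C\rho, \tag{14}$$

once $b$ is large enough. We now fix $b$, which does not depend on $\kappa$.

*Step 4: one of the many passages improves the defect.* Condition on $\mathcal F_{k_2}$ and take $N_{k_2}$ pairwise separated $A_0$-close cubes. At the center $s$ of each, its track supplies a passage with
$$|\mathbf W_{k_2}(s)-w(x,y,s)|\le(A_0+2)t_{k_2}^H.$$
The remainders $(\mathbf W-\mathbf W_{k_2})(s)$ at these centers are independent Gaussian vectors with standard deviations $\asymp\rho$. Each makes the defect of its passage at most $\rho^{1+\kappa}$ with probability at least $\pi_\rho=c\rho^{\kappa m'}$. Therefore

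$$\mathbb P(\Delta>\rho^{1+\kappa}\mid\mathcal F_{k_2})\le e^{-\pi_\rho N_{k_2}} .$$

The number $2^{-K}$ is bounded by a positive power of $\rho$ that does not depend on $\kappa$. We can thus choose $\kappa$ so small that $\pi_\rho\ge\lambda_02^{-K}$ for small $\rho$. Iterating (12) over the $k_2-k_1\ge K$ intervening levels gives
$$\mathbb P(\Delta>\rho^{1+\kappa}\mid\mathcal F_{k_1})\le e^{-\lambda_0N_{k_1}}.$$
By (8), (13) and (14), the probability in (7) is at most $q^{K/2}+C\rho$. This proves the Proposition. ∎

Summing (7) over $\rho=\rho_1^{(1+\kappa)^j}$ gives

$$\mathbb P(\rho_2<\Delta\le\rho_1)\le C\rho_1^{\alpha_1}, \tag{15}$$

whenever $\rho_1$ is small, $\eta\le\rho_2^{2/H}$, and $B$ lies in a ball of radius $1/\rho_1$.

**C. Matching to the cutoff and the laminar speed.** Since $v_F\le C$, it suffices to prove (4b) for small $\delta=u_0+\eta>0$. Put

$$\nu=\frac{\gamma^p}{2},\qquad\beta=\frac{\nu\alpha_1}{5},\qquad\varepsilon=\delta^{H\nu/2},\qquad\Lambda=\varepsilon^{-\beta},\qquad N=\lceil\Lambda^2\rceil,\qquad N'=N+\ell,$$

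with $\ell$ as in Lemma 2. Call $N'$ consecutive blocks *regular* if all their $M_n$ are at most $\Lambda$. Irregularity has probability smaller than every power of $\varepsilon$. All displacements below are bounded by $N'+\sum M_n$, whose $L^2$ norm is at most $CN$. Hence any event of probability $O(\varepsilon)$ contributes only $O(1)$ to their means.

In a regular block, (6) shows that an error $\rho\le2\varepsilon$ grows to at most $\rho^\nu$. Since $\delta^\nu\le\varepsilon$, we have $|g_j-g_j^0|\le\varepsilon$, and every admissible path, sampled at the ends of blocks, is an $\varepsilon$-chain.

Let $D$ be the supremum of $\mathbf e\cdot(x_N-x_0)$ over all $\varepsilon$-chains of $N$ blocks, and put $a=\mathbb ED/(pN)$. Then $|a|\le C$, and by (3)

$$v_F(u_0,\eta)\le a+C/N,\qquad v_\infty\le a. \tag{16}$$

It remains to show that a material set travels almost as fast as these chains. The argument uses only that the cutoff is at most $\delta$. It therefore applies both to the given $\eta$ and to $\eta=0$.

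Let $F_0$ be the material image of the half-space at the start of a block, and condition on it. Renumber the following blocks from $1$, and let $F_j=g_j(F_{j-1})$. Choose $x_0\in F_0$ with $\mathbf e\cdot x_0\ge\xi(F_0)-1$. Let $D_0$ be the largest displacement along $\mathbf e$ of an $\varepsilon$-chain of $N'$ blocks that starts at $x_0$.

By Lemma 2 and periodicity, with probability at least $1-\varepsilon$ such a chain can use its first $\ell$ blocks to reach a lattice translate of the best starting point for the next $N$ blocks. Hence

$$\mathbb ED_0\ge pNa-C\ell\Lambda. \tag{17}$$

Put $R=N'(p\Lambda+1)\le C\Lambda^3$. For $|\zeta|\le R$ define bounded bodies backward in time by

$$B_{N'}=\{x:\ |x-x_0|\le R+2,\ \ \mathbf e\cdot(x-x_0)\ge\zeta\},$$
$$B_{j-1}=g_j^{-1}\{x:\operatorname{dist}(x,B_j)\le2\varepsilon\}.$$

Let $E_j$ be the event $\operatorname{dist}(F_j,B_j)\le2\varepsilon$. It says that the target can be reached without using jumps before time $j$. If the blocks are regular and $D_0>\zeta$, then $x_0\in B_0$, so $E_0$ holds. On the other hand, $E_{N'}$ implies
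$$\Xi:=\xi(F_{N'})-\xi(F_0)\ge\zeta-2.$$

Let $\Delta_j$ be the defect of block $j$ for the bodies $F_{j-1}$ and $B_j$. Both bodies are independent of that block. For regular blocks we claim that

$$E_{j-1}\setminus E_j\ \subset\ \{\varepsilon^{1/\nu}<\Delta_j\le(2\varepsilon)^\nu\}. \tag{18}$$

On $E_{j-1}$, some trajectory starts within $2\varepsilon$ of a point of $F_{j-1}$ and ends within $2\varepsilon$ of a point of $B_j$. Carry the first point forward and the second backward to the end of the core. Form a passage with $s_l$ taken from the first for $l<m$, and from the second for $l\ge m$. Estimating its defect takes at most $d+m+1\le p$ of the steps counted in (6). Thus $\Delta_j\le(2\varepsilon)^\nu$.

Conversely, suppose that a passage has defect at most $\rho=\varepsilon^{1/\nu}$. Let $\tilde s$ describe the true trajectory from its initial point. For $1\le k\le m'$,

$$|\tilde s_{k+1}-s_{k+1}|\le|\tilde s_{k+1-d}-s_{k+1-d}|+\rho+\Lambda\sum_{l\in S_k}|\tilde s_l-s_l|^\gamma .$$

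These $m'$ steps and the last $d$ phases again number at most $p$. So $\operatorname{dist}(F_j,B_j)\le\rho^\nu=\varepsilon$, and $E_j$ holds. This proves (18).

We now apply (15), conditionally on all blocks other than $j$. We have $\eta\le\delta=(\varepsilon^{1/\nu})^{2/H}$. If the blocks after $j$ are regular, then $B_j$ lies in a ball of radius $2R+2\le(2\varepsilon)^{-\nu}$. Summing over $j$ gives

$$\mathbb P(D_0>\zeta)\le\mathbb P(\Xi\ge\zeta-2)+C\Lambda^2\varepsilon^{\nu\alpha_1}.$$

Integrate over $|\zeta|\le R$. For regular blocks, $|D_0|$ and $|\Xi|$ are at most $R$. The error term contributes $C\Lambda^5\varepsilon^{\nu\alpha_1}=C$. Together with (17), this gives
$$\mathbb E\,\Xi\ge pNa-C\ell\Lambda,$$
uniformly in $F_0$. Repeating the estimate every $N'$ blocks, we obtain

$$v_F(0,\eta)\ge a-C\ell/\Lambda,\qquad v_\infty\ge a-C\ell/\Lambda. \tag{19}$$

Since $v_F(u_0,\eta)\ge v_F(0,\eta)$, (16) and (19) place both $v_F(u_0,\eta)$ and $v_\infty$ within $C\varepsilon^{\beta/2}$ of $a$. This is (4b), with $\alpha=H\nu\beta/4$. The Theorem is proved. ∎

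We can now compare with [3]. For fixed $n$, (6) and dominated convergence show that $\mathbb EX_{dn}$ is continuous at $u_0=0$. By (3) and (4a), $v_F(u_0,\eta)\to v_F(0,\eta)\ge c$ as $u_0\to0$, for every fixed $\eta$. In units of the large eddies, the two sets of results are as follows.

| Regime | Prediction of [3] | Proved for the flows (2) |
|---|---|---|
| A | $v_F\sim1/\ln U$ or $1/\sqrt{\ln U}$ | $v_F\to v_F(0,\eta)\ge c$ |
| B | $v_F\sim1$ | $v_F=v_\infty+O((u_0+\eta)^\alpha)$ |
| C | $v_F\sim1/\sqrt{\ln(\eta/r_0)}$ | $v_F=v_\infty+O((u_0+\eta)^\alpha)$, with the same $v_\infty$ |

For Kolmogorov scaling, $\eta=\mathrm{Re}^{-3/4}$ and $u_{rms}^2$ is proportional to $1-\eta^{2/3}$. The Theorem then reads

$$\frac{v_F}{u_{rms}}=c_\infty+O\big(U^{-\alpha}+\mathrm{Re}^{-3\alpha/4}\big),\qquad c_\infty>0, \tag{20}$$

uniformly in $r_0/\eta$. The constant $c_\infty$ depends on $d$, $\phi$ and $\mathbf e$. It is fixed by the fastest fluid particles in the inviscid flow and does not involve the chemistry. When $u_0$ is small and $\eta\le u_0^{2/\alpha}$, (4a) and (4b) also confine the correction between two powers:
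$$u_0/3\le v_F-v_\infty\le Cu_0^\alpha.$$

The exponent $\alpha$ given by the proof is small, and we have not found its optimal value. The proof uses the shear structure of each phase, so it does not cover the isotropic Kraichnan ensemble or Navier–Stokes turbulence. Being asymptotic, (20) does not exclude a good logarithmic fit over the finite range of $U$ in the experiments discussed in [3]. It does show that a logarithmic law cannot follow from incompressibility and Kolmogorov scaling alone.

**References**

1. G. Damköhler, Z. Elektrochem. **46**, 601 (1940); K. I. Shchelkin, NACA Tech. Memo. 1110 (1947).
2. V. Yakhot, Combust. Sci. Technol. **60**, 191 (1988).
3. M. Chertkov and V. Yakhot, *Propagation of a Huygens front through turbulent medium*, Phys. Rev. Lett. **80**, 2837 (1998).
4. J. Xin and Y. Yu, Commun. Math. Sci. **8**, 1067 (2010).
5. P. Cardaliaguet, J. Nolen and P. E. Souganidis, arXiv:1003.4160.
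6. P. Cardaliaguet and P. E. Souganidis, arXiv:1110.1760; D. Burago, S. Ivanov and A. Novikov, arXiv:1712.08395; Y. P. Zhang and A. Zlatoš, arXiv:2202.08254.
7. J. Xin, Y. Yu and P. Ronney, arXiv:2401.14575.
8. A. J. Majda and P. E. Souganidis, J. Stat. Phys. **83**, 933 (1996).
9. M. Cranston, M. Scheutzow and D. Steinsaltz, Electron. Commun. Probab. **4**, 91 (1999).
10. D. Dolgopyat, V. Kaloshin and L. Koralov, arXiv:math/0205033.
11. P.-A. Guihéneuf and A. Koropecki, arXiv:1609.01222; C. Freijo and F. Tal, arXiv:2510.11989.
12. M. Avellaneda and A. J. Majda, Commun. Math. Phys. **131**, 381 (1990).
13. R. T. Pierrehumbert, Chaos Solitons Fractals **4**, 1091 (1994).
14. A. R. Kerstein, W. T. Ashurst and F. A. Williams, Phys. Rev. A **37**, 2728 (1988).
15. R. J. Adler and J. E. Taylor, *Random Fields and Geometry* (Springer, 2007), Chs. 1–2.
16. D. Dolgopyat, V. Kaloshin and L. Koralov, Ann. Probab. **32**, 1 (2004).
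17. M. Hairer and J. C. Mattingly, *Yet another look at Harris' ergodic theorem for Markov chains*, arXiv:0810.2777.
18. Y. Peres, Commun. Math. Phys. **177**, 417 (1996).
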